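\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\ex{\mathrm{ex}}

\title{Generic solutions of long linear equations in sparse sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A solution of a linear equation is called generic if it satisfies no linear relation other than the equation itself. It is known from the polynomial method that, for a fixed translation-invariant equation in at least three variables, a subset of $\F_q^n$ with no generic solution has size $O(N^{1-\delta})$, where $N=q^n$. Frederickson and Yepremyan recently asked whether $\delta$ can be made to tend to $1$ as the number of variables grows. We show that over a prime field it can, for every choice of coefficients, and we find the rate: for an equation in $m$ variables the extremal size is $N^{\Theta(1/m)}$. More generally, for any system of boundedly many translation-invariant equations with coefficients in the prime field, the extremal size is $N^{\Theta(1/g)}$, where $g$ is the length of the shortest equation implied by the system. The restriction to the prime field is necessary. Our argument does not use the polynomial method. It therefore also applies to subsets of $\{1,\dots,N\}$, where it treats long equations with bounded coefficients under a coprimality condition that cannot be dropped.
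\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $q$ be a power of a prime $p$, and write $N=q^n$. We are interested in how large a subset of $\F_q^n$ has to be before it must contain a solution of a given system $\cE$ of linearly independent equations
\[
\sum_{i=1}^m c_{ia}x_i=0\qquad(a=1,\dots,r).
\]
We assume that $\cE$ is \emph{invariant}, meaning that the coefficients of each equation add up to zero, since otherwise an affine hyperplane contains no solutions. An invariant system has constant solutions, and usually many other degenerate ones, so one must decide which solutions to count. The most demanding choice is to count only the \emph{generic} ones. These are the solutions for which every linear relation $\sum_i\lambda_ix_i=0$ is a linear combination of the given equations. We write $\ex(n,\cE)$ for the largest size of a subset of $\F_q^n$ that contains no generic solution.

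For three-term progressions, Ellenberg and Gijswijt \cite{EG}, following Croot, Lev and Pach \cite{CLP}, proved that $\ex(n,\cE)=O(N^{1-\delta})$ for some $\delta>0$. For longer equations it takes further work to exclude degenerate solutions. This was done, for various classes of systems and notions of degeneracy, by Mimura and Tokushige \cite{MT}, Sauermann \cite{Sau}, van Dobben de Bruyn and Gijswijt \cite{DG}, and Gijswijt \cite{Gij}. In particular, a bound of the form $O(N^{1-\delta})$ is known for every single invariant equation in at least three variables.

One expects much more than this when the equation is long. Ruzsa \cite{Ruz} showed that a subset of $[N]=\{1,\dots,N\}$ with no solution of $x_1+\dots+x_k=y_1+\dots+y_k$ in distinct integers has size $O(N^{1/k})$. Frederickson and Yepremyan \cite{FY} have studied generic solutions of symmetric equations in $2k$ variables, where the natural threshold is again $N^{1/k}$. Such bounds come from comparing two representations of the same sum, so they rely on the coefficients pairing off. In \cite[Section 8]{FY}, Frederickson and Yepremyan point out that for equations in $2k+1$ variables one has only the bound $O(N^{1-\delta})$, with $\delta=\delta_q(k)$, and they ask whether $\delta_q(k)$ can be taken to tend to $1$ with $k$.

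We shall consider the strongest form of this question, in which the equation is prescribed in advance, and we shall allow systems as well. Define the \emph{girth} of $\cE$ to be the least number of variables that appear in a non-trivial linear combination of its equations. Thus a single equation with $m$ non-zero coefficients has girth $m$. Our main result says that the girth determines the exponent of $\ex(n,\cE)$ up to a constant factor.

\begin{theorem}\label{main}
Let $\cE$ be an invariant system of $r$ linearly independent equations in $m$ variables, with coefficients in $\F_p$ and girth $g\geq3$. Then for every power $q$ of $p$ and every $n\geq1$,
\[
q^{-1}N^{1/(g-1)}\leq\ex(n,\cE)\leq KN^{C/g},
\]
where $C=2^{15}r^2p^{4r+6}$ and $K$ depends only on $q$ and $m$.
\end{theorem}

The lower bound is an easy greedy argument. As far as we know, it had not previously been shown for a general equation that the exponent in the upper bound even tends to zero. As an illustration, if $m$ is a multiple of $p$, then any $KN^{C/m}$ distinct vectors in $\F_p^n$ include $m$ that sum to zero and of which every $m-1$ are linearly independent. The theorem may be compared with the result of Kostochka and Pyber \cite{KP} that a graph with $n$ vertices and $n^{1+\epsilon}$ edges contains a subdivision of a given clique whose size is bounded in terms of $\epsilon$.

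If $\cE$ cannot be written with coefficients in $\F_p$, then $\F_p^n$ contains no generic solution (Proposition \ref{subfield}). So we obtain a complete answer to the question above.

\begin{corollary}\label{answer}
Let $q\geq3$. If $q$ is prime, then every invariant equation $\cE$ with $2k+1$ non-zero coefficients satisfies $\ex(n,\cE)=O(N^{1-\delta_q(k)})$ with $\delta_q(k)=1-O_q(1/k)$, and this rate is best possible. If $q=p^e$ with $e>1$, then for every $k\geq1$ there is such an equation with $\ex(n,\cE)\geq N^{1/e}$.
\end{corollary}

The same method works in the integers. There the bounds known for solutions in distinct integers include $O(N^{1/2-c})$ for symmetric equations in at least six variables, due to Bukh \cite{Buk}, and $O(N^{1/2})$ for all equations whose coefficients can be split into two zero-sum classes, due to Gir\~ao, Hurley, Illingworth and Michel \cite{GHIM}. Any two integers are linearly dependent, so genericity must now be measured against relations with bounded coefficients.

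\begin{theorem}\label{integers}
For every $L$ there is a constant $C=C(L)$ with the following property. Let $c_1,\dots,c_m$ be non-zero integers in $[-L,L]$ with sum zero, and suppose that for every prime at least $g\geq1$ of them are not divisible by that prime. Then for every $H$ there is $K=K(L,m,H)$ such that every $A\subset[N]$ with $|A|\geq KN^{C/g}$ contains a solution of $\sum_ic_ix_i=0$ for which every integer relation $\sum_i\lambda_ix_i=0$ with $\max_i|\lambda_i|\leq H$ is a multiple of the equation.
\end{theorem}

When $g$ is proportional to $m$, the exponent is again of the correct order. Example \ref{digits} shows that $g$ cannot be replaced by $m$ in general.

Let us describe the proof in the case of one equation over $\F_p$. Some coefficient occurs many times, and we may suppose that it is $1$. We gather some of the variables with this coefficient into boundedly many groups of size $j$, where $j$ is proportional to $m$, and treat the sum of each group as a single variable. We call a sum of $j$ elements of $A$ \emph{flexible} if it has representations that are as independent as possible of any given bounded list of vectors. It is then enough to solve the contracted equation generically, with the new variables taking flexible values.

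We do not show that most sums are flexible. What we show, in Section \ref{flexsec}, is that the set of flexible sums is almost invariant under translation by $A$, in a weak spectral sense that is introduced in Section \ref{invsec}. This property turns out to be enough for two quite different purposes. First, it allows boundedly many flexible sums to absorb \emph{all} the remaining variables, however many there are and whatever their coefficients. This produces a solution of the contracted equation, but a highly degenerate one. Secondly, as we show in Section \ref{gridsec}, it leaves room to perturb the flexible sums around a cycle, and the perturbation destroys every unwanted relation at once. These steps are put together in Section \ref{mainsec}, and Section \ref{intsec} deals with the integers.

Several of the tools are familiar. Lemma \ref{levelset} is the level-set argument from the discrete Cheeger inequality \cite{Dod}. Lemma \ref{collision} plays the same role as Janzer's estimates for degenerate cycles in graphs \cite{Jan}. Lemma \ref{box} rests on the convexity argument of Erd\H os for complete multipartite hypergraphs \cite{Erd}. We give proofs of all three.

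\section{A weak notion of invariance}\label{invsec}

In this section and the next two, $G$ is either $\F_q^n$ or $\Z$, and the \emph{scalars} are $\F_q$ or $\Z$ accordingly. We fix a non-empty set $A\subset G$, which in the second case is contained in $[N]$. We write $\mu$ for the uniform probability measure on $A$, and $\sigma$ for the distribution of $b-b'$ when $b$ and $b'$ are chosen independently from $\mu$.

All functions are real and finitely supported. Convolutions and the norm $\|f\|=(\sum_xf(x)^2)^{1/2}$ are taken with respect to counting measure. The dual group, $\F_q^n$ or $\R/\Z$, carries its Haar probability measure, so that $\|f\|^2=\E_\xi|\hat f(\xi)|^2$.

We shall often use the following observation. If $\nu$ is a probability measure and $f$ is non-negative and not identically zero, then the numbers
\begin{equation}\label{logconvex}
a_k=\|\nu^{*k}*f\|^2=\E_\xi|\hat\nu(\xi)|^{2k}|\hat f(\xi)|^2\qquad(k\geq0)
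\end{equation}
are positive and, by the Cauchy-Schwarz inequality, form a log-convex sequence. That is, the ratios $a_{k+1}/a_k$ are non-decreasing. The same is true on $G\times G$.

For a finite set $D\subset G$, define
\[
\kappa(D)=\max\{\|\mu*f\|^2:\ \|f\|=1,\ f\text{ is supported in }D\},
\]
with $\kappa(\emptyset)=0$. The maximum is attained by a non-negative function. A coset of a subgroup that contains $A$ has $\kappa=1$, and a single point has $\kappa=1/|A|$. The sets we care about will have $\kappa\geq|A|^{-\epsilon}$ for a small constant $\epsilon$.

It is sometimes convenient for the test function to be the characteristic function of a set. This can be arranged at a modest cost.

\begin{lemma}\label{levelset}
If $\kappa(D)\geq\delta>0$, then there is a non-empty set $D_0\subset D$ such that $\|\mu*1_{D_0}\|^2\geq\frac12\delta^2|D_0|$.
\end{lemma}

\begin{proof}
Let $f\geq0$ attain the maximum, so that $\sum_{x,y}\sigma(x-y)f(x)f(y)\geq\delta$. Write $f(x)f(y)$ as the product of the smaller and the larger of the two values. Since $\sum_{x,y}\sigma(x-y)\max\{f(x)^2,f(y)^2\}\leq2$, the Cauchy-Schwarz inequality gives
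\[
\sum_{x,y}\sigma(x-y)\min\{f(x)^2,f(y)^2\}\geq\delta^2/2.
\]
If $D(t)=\{x:f(x)^2>t\}$, then the left-hand side equals $\int_0^\infty\|\mu*1_{D(t)}\|^2\,dt$, while $\int_0^\infty|D(t)|\,dt=1$. So one of the non-empty sets $D(t)$ has the required property.
\end{proof}

The next lemma is the one that will absorb the unwanted variables. Fix a positive integer $M$. Call $s\in G$ a \emph{root of depth $0$} for $D$ if $s\in D$. Call it a \emph{root of depth $h+1$} if there are more than $M$ elements $b\in A$ for which $s-b$ is a root of depth $h$. Thus, given a root $s$ of depth $h$, we can choose $y_1,\dots,y_h\in A$ one after another, avoiding any $M$ values we please at each step, in such a way that $s-y_1-\dots-y_h\in D$.

It will be essential that the power of $\delta$ in the lemma does not depend on the depth.

\begin{lemma}\label{roots}
Suppose that $\kappa(D)\geq\delta>0$ and that $|A|\geq16m^2M\delta^{-2}$. Then $D$ has a root of depth $h$ for every $h\leq m$.
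\end{lemma}

\begin{proof}
Let $D_h$ be the set of roots of depth $h$. Suppose that $\kappa=\kappa(D_h)>0$, and let $f\geq0$ attain the maximum in its definition. Put $F=\mu*f$. Then $\|F\|^2=\kappa$, and $\|\mu*F\|^2\geq\kappa\|F\|^2$ by log-convexity.

Write $F=F_1+F_2$, where $F_1$ is the restriction of $F$ to $D_{h+1}$. If $s\notin D_{h+1}$, then at most $M$ terms of the average $F(s)=\E_{b\in A}f(s-b)$ are non-zero, so
\[
F(s)^2\leq\frac M{|A|}\,\E_{b\in A}f(s-b)^2.
\]
Hence $\|\mu*F_2\|^2\leq\|F_2\|^2\leq M/|A|$. Since $\|F_1\|\leq\|F\|=\kappa^{1/2}$, the triangle inequality shows that
\[
\kappa(D_{h+1})^{1/2}\geq\kappa^{1/2}-\Bigl(\frac M{\kappa|A|}\Bigr)^{1/2}.
\]
As long as $\kappa\geq\delta/4$, the term subtracted is at most $\delta^{1/2}/2m$. By induction, $\kappa(D_h)^{1/2}\geq(1-h/2m)\delta^{1/2}$ for every $h\leq m$, and in particular $D_h$ is not empty.
\end{proof}

\section{Sums with generic representations}\label{flexsec}

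Fix an integer $j\geq2$ and a finite set $\Lambda$ of scalars that contains $0$ and $1$. (In $\F_q^n$ we shall take $\Lambda=\F_q$.) Call $s\in G$ \emph{flexible} if for every set $W\subset G$ of size at most $M$ there are $x_1,\dots,x_j\in A$ such that $x_1+\dots+x_j=s$ and
\[
\sum_{i=1}^j\lambda_ix_i\notin W\quad\text{for every non-constant }\lambda\in\Lambda^j.
\]
Let $\Phi$ be the set of flexible elements.

To explain the definition, let $\Lambda_0\subset\Lambda$, and call a solution of a system \emph{$\Lambda_0$-generic} if each of its relations with coefficients in $\Lambda_0$ is a linear combination of the equations.

\begin{lemma}\label{expand}
Let $(z_1,\dots,z_k)$ be a $\Lambda_0$-generic solution of a system, and suppose that $z_1\in\Phi$ and $|\Lambda_0|^k\leq M$. Then there are $x_1,\dots,x_j\in A$ such that $(x_1,\dots,x_j,z_2,\dots,z_k)$ is a $\Lambda_0$-generic solution of the system obtained by replacing the first variable by a sum of $j$ new ones.
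\end{lemma}

\begin{proof}
Apply the definition to $z_1$, with $W$ the set of all $-\sum_{i\geq2}\beta_iz_i$ with $\beta_i\in\Lambda_0$. In any relation of the new tuple with coefficients in $\Lambda_0$, the elements $x_1,\dots,x_j$ must have equal coefficients. It therefore comes from a relation of the old tuple with coefficients in $\Lambda_0$.
\end{proof}

If a sum is not flexible, then it almost determines some other linear combination of its summands. To show that this is unusual, we shall compare collision probabilities. Let $X_1,\dots,X_j$ be independent with distribution $\mu$. For a vector $\lambda$ of scalars, let $f_\lambda$ be the distribution of the pair $(\sum_iX_i,\sum_i\lambda_iX_i)$. Also, let $\pi_k=\|\mu^{*k}\|^2$, so that $\pi_0=1$ and $\pi_1=1/|A|$.

\begin{lemma}\label{collision}
If $\lambda$ is not constant, then $\|f_\lambda\|^2\leq\pi_{j-1}/|A|$.
\end{lemma}

\begin{proof}
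Put $w=|\hat\mu|^2$, so that $\pi_k=\E_\xi w(\xi)^k$. By Parseval's identity,
\[
\|f_\lambda\|^2=\E_{\xi,\eta}\prod_{i=1}^jw(\xi+\lambda_i\eta).
\]
Let $I$ be the set of $i$ with $\lambda_i\neq\lambda_1$, and let $k=|I|$. Then $1\leq k\leq j-1$. By the inequality between the arithmetic and geometric means, the expression above is at most
\[
\frac1k\sum_{i\in I}\E_{\xi,\eta}\,w(\xi+\lambda_1\eta)^{j-k}w(\xi+\lambda_i\eta)^k.
\]
For $i\in I$ the map $(\xi,\eta)\mapsto(\xi+\lambda_1\eta,\xi+\lambda_i\eta)$ is a surjective endomorphism, so it preserves Haar measure. Each expectation is therefore $\pi_{j-k}\pi_k$, which is at most $\pi_1\pi_{j-1}$ by log-convexity.
\end{proof}

\begin{proposition}\label{flexible}
Let $\theta=\frac12N^{-1/j}$. If $|A|\geq4M|\Lambda|^{2j}\theta^{-2}$, then $\kappa(\Phi)\geq\theta/4$.
\end{proposition}

\begin{proof}
Let $f=\mu^{*j}$. This is a probability measure supported on at most $jN$ points, so $\pi_j\geq(jN)^{-1}\geq\theta^j$. Since $\pi_0=1$, log-convexity gives
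\[
\pi_{j+1}/\pi_j\geq\pi_j/\pi_{j-1}\geq\theta.
\]

Write $f=f_1+f_2$, where $f_1$ is the restriction of $f$ to $\Phi$. If $s\notin\Phi$, then there is a set $W_s$ of size at most $M$ such that every representation of $s$ satisfies $\sum_i\lambda_ix_i\in W_s$ for some non-constant $\lambda\in\Lambda^j$. Therefore $f(s)\leq\sum_\lambda\sum_{z\in W_s}f_\lambda(s,z)$, where $\lambda$ runs over the non-constant elements of $\Lambda^j$. Applying the Cauchy-Schwarz inequality, summing over $s$, and using Lemma \ref{collision}, we find that
\[
\|f_2\|^2\leq M|\Lambda|^j\sum_\lambda\|f_\lambda\|^2\leq\frac{M|\Lambda|^{2j}\pi_j}{\theta|A|}\leq\frac{\theta\pi_j}4.
\]
On the other hand, $\|\mu*f\|^2=\pi_{j+1}\geq\theta\pi_j$. It follows that $\|\mu*f_1\|\geq\frac12(\theta\pi_j)^{1/2}$. Since $\|f_1\|^2\leq\pi_j$, this proves the result.
\end{proof}

\section{Making room for perturbations}\label{gridsec}

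We now pass from $\Phi$ to a set $P$ that is still almost invariant, and all of whose elements can be moved in many fixed directions and land in $\Phi$. Because the directions are fixed, we shall be able to choose a degenerate solution in $P$ first and perturb it afterwards.

\begin{lemma}\label{box}
Let $\nu$ be a symmetric probability measure on $G\times G$, and let $E\subset G\times G$ be a non-empty finite set with $\|\nu*1_E\|^2\geq\delta|E|$. Choose $z_1,\dots,z_\ell,z'_1,\dots,z'_\ell$ independently from $\nu$, and let $E'$ be the set of $s$ such that $s+z_i+z'_k\in E$ for all $i$ and $k$. Then
\[
\E\|\nu*1_{E'}\|^2\geq\delta^{6\ell^2}|E|.
\]
\end{lemma}

\begin{proof}
Let $v_1$ and $v_2$ be two further independent samples from $\nu$. The left-hand side is
\[
\sum_s\E\prod_{i,k\leq\ell}\ \prod_{t\leq2}1_E(s+z_i+z'_k+v_t).
\]
Applying Jensen's inequality to the three families of variables in turn, we see that the term corresponding to $s$ is at least $\phi(s)^{2\ell^2}$, where $\phi=\nu^{*3}*1_E$. Now $\sum_s\phi(s)=|E|$, and $\sum_s\phi(s)^2\geq\delta^3|E|$ by log-convexity. One more application of Jensen's inequality, this time with the probability measure $\phi/|E|$, gives $\sum_s\phi(s)^{2\ell^2}\geq\delta^{3(2\ell^2-1)}|E|$. This is enough, since $\delta\leq1$.
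\end{proof}

The perturbations will have to cancel, so we need to be able to subtract them as well as add them. There is no reason for $\Phi$ to be symmetric, and it is to get round this that we have stated the lemma in $G\times G$.

Call a sequence \emph{$\Lambda$-independent} if it has no non-trivial relation with coefficients in $\Lambda$. Note that, given $k$ elements, there are at most $|\Lambda|^{k+1}$ choices of a further element that has a non-zero coefficient in a relation with them whose coefficients lie in $\Lambda$.

\begin{lemma}\label{grid}
Let $\kappa(D)\geq\delta>0$, let $\delta'=\frac12(\delta^2/2)^{24\ell^2}$, and suppose that $|A|\geq2\ell|\Lambda|^{2\ell}/\delta'$. Then there are a $\Lambda$-independent sequence $d_1,\dots,d_\ell,d'_1,\dots,d'_\ell$, a finite set $P$ with $\kappa(P)\geq\delta'$, and an element $s'$, such that for all $i$ and $k$ we have
\[
P+d_i+d'_k\subset D\qquad\text{and}\qquad s'-d_i-d'_k\in D.
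\]
\end{lemma}

\begin{proof}
Let $D_0$ be given by Lemma \ref{levelset}, and put $\epsilon=\delta^2/2$. Let $\nu$ be the distribution of $(d,-d)$, where $d$ is chosen from $\sigma$. For any finite sets $X,Y\subset G$ we have
\begin{equation}\label{product}
\|\nu*1_{X\times Y}\|^2=\E_z|X\cap(X+z)|\,|Y\cap(Y-z)|,
\end{equation}
where $z$ has distribution $\sigma*\sigma$. Moreover,
\[
\E_z|X\cap(X+z)|=\|\sigma*1_X\|^2=\|\mu*\mu*1_X\|^2.
\]
When $X=Y=D_0$ the two factors in \eqref{product} are equal, and each has expectation at least $\epsilon^2|D_0|$ by log-convexity. Thus $E=D_0\times D_0$ satisfies $\|\nu*1_E\|^2\geq\epsilon^4|E|$.

Apply Lemma \ref{box}, writing $z_i=(d_i,-d_i)$ and $z'_k=(d'_k,-d'_k)$. The set $E'$ is a product $P\times Q$, where $P$ consists of those $s$ for which every $s+d_i+d'_k$ lies in $D_0$, and $Q$ of those $s$ for which every $s-d_i-d'_k$ does. Both have size at most $|D_0|$. So the random variable $\|\nu*1_{P\times Q}\|^2$ is at most $|D_0|^2$, and its expectation is at least $2\delta'|D_0|^2$.

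Every point has $\sigma$-measure at most $1/|A|$, so the probability that the $d_i$ and $d'_k$ fail to be $\Lambda$-independent is at most $2\ell|\Lambda|^{2\ell}/|A|\leq\delta'$. Hence there is a $\Lambda$-independent choice for which $\|\nu*1_{P\times Q}\|^2\geq\delta'|D_0|^2$. For this choice \eqref{product} gives
\[
\delta'|D_0|^2\leq|Q|\,\|\mu*\mu*1_P\|^2\leq|Q|\,|P|\,\kappa(P)\leq|D_0|^2\kappa(P).
\]
Therefore $\kappa(P)\geq\delta'$ and $Q$ is not empty. Take $s'$ to be any element of $Q$.
\end{proof}

The following statement collects everything we shall need from the last three sections.

\begin{proposition}\label{tool}
Given $j\geq2$, $\ell$, $m$, $M$ and $\Lambda$, there is a constant $K$, depending only on $j,\ell,m,M$ and $|\Lambda|$, with the following property. If $|A|\geq KN^{96\ell^2/j}$, then there are a $\Lambda$-independent sequence $d_1,\dots,d_\ell,d'_1,\dots,d'_\ell$, a finite set $P$ and an element $s'$ such that
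\begin{itemize}
\item $P+d_i+d'_k\subset\Phi$ and $s'-d_i-d'_k\in\Phi$ for all $i$ and $k$;
\item $P$ has a root of depth $h$ for every $h\leq m$, and in particular $|P|>M$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Proposition \ref{flexible}, then Lemma \ref{grid} with $D=\Phi$ and $\delta=N^{-1/j}/8$, and then Lemma \ref{roots} to $P$. The number $\delta'$ is a constant multiple of $N^{-48\ell^2/j}$. The three lower bounds required of $|A|$ are therefore constant multiples of $N^{2/j}$, $N^{48\ell^2/j}$ and $N^{96\ell^2/j}$.
\end{proof}

\section{Proof of the main theorem in $\F_q^n$}\label{mainsec}

\begin{proof}[Proof of Theorem \ref{main}]
For the lower bound, let $A$ be maximal subject to every set of at most $g$ of its elements being linearly independent. Since $g\geq3$, the entries of a generic solution are distinct, and some $g$ of them are dependent. So $A$ contains no generic solution. By maximality every vector is a linear combination of at most $g-1$ elements of $A$, which gives $N\leq(q|A|)^{g-1}$.

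The upper bound is trivial if $g\leq C$, so assume that $g>C$. Set
\[
R=2p^{r+2},\qquad\ell=3rR,\qquad j=\lfloor g/(2Rp^r)\rfloor,\qquad\Lambda=\F_q,\qquad M=q^{2\ell+m}.
\]
Then $2\leq j\leq m$ and $j\geq g/(8p^{2r+2})$, so
\[
96\ell^2/j\leq27648\,r^2p^{4r+6}/g\leq C/g.
\]
Hence if $|A|\geq KN^{C/g}$ for a suitable $K=K(q,m)$, we may take $d_i$, $d'_k$, $P$ and $s'$ as in Proposition \ref{tool}. We shall find a generic solution in $A$ in three steps.

\medskip
\noindent\emph{Contracting the system.} Let $c_i=(c_{i1},\dots,c_{ir})\in\F_p^r$ be the vector of coefficients of $x_i$. Call a vector \emph{popular} if it equals $c_i$ for at least $g/p^r$ values of $i$. The popular vectors span $\F_p^r$: a non-zero linear functional that vanished on all of them would give a non-trivial combination of the equations involving fewer than $g$ variables. After row operations, we may therefore assume that the standard basis vectors $e_1,\dots,e_r$ are popular.

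For each $a\leq r$, set aside $2R$ disjoint groups of $j$ variables with coefficient vector $e_a$. Let $J$ index the variables that are left. Since $\cE$ is invariant and $p$ divides $R$, we have $\sum_{i\in J}c_i=0$. Replacing each group by its sum, we obtain the system
\begin{equation}\label{contracted}
\sum_{t=1}^R(u_{a,t}+u'_{a,t})+\sum_{i\in J}c_{ia}y_i=0\qquad(a=1,\dots,r).
\end{equation}
By repeated use of Lemma \ref{expand}, it is enough to find a generic solution of \eqref{contracted} with every $u_{a,t}$ and $u'_{a,t}$ in $\Phi$ and every $y_i$ in $A$.

\medskip
\noindent\emph{Absorbing the remaining variables.} We partition $J$ into \emph{strings}, and the strings into \emph{batches}, as follows. Suppose that $c\in\F_p^r$ occurs $ph+h'$ times among the $c_i$ with $i\in J$, where $0\leq h'<p$. If $h>0$, form a batch of $p$ strings of length $h$ out of these indices. The indices left over, for all $c$ together, form one last batch of strings of length $1$.

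There are at most $2p^{r+1}$ strings in all. All indices in a string $\rho$ have the same coefficient vector, which we call $c_\rho$. Within each batch the strings have a common length and the vectors $c_\rho$ add up to zero. (For the last batch this is because $\sum_{i\in J}c_i=0$.)

For each batch choose a root $s$ for $P$ whose depth is the common length of its strings. For each string $\rho$ in the batch, choose elements $y_i\in A$ $(i\in\rho)$ such that
\[
s_\rho:=s-\sum_{i\in\rho}y_i\in P.
\]
Since we may avoid $M$ values at each step, we can arrange that the $y_i$ $(i\in J)$, together with all the $d_i$ and $d'_k$, are linearly independent. When we form $\sum_\rho c_{\rho a}s_\rho$, the root of each batch cancels, so
\[
\sum_\rho c_{\rho a}s_\rho+\sum_{i\in J}c_{ia}y_i=0\qquad(a=1,\dots,r).
\]
For each $a$, regard $c_{\rho a}$ as an integer between $0$ and $p-1$, and make a list in which each $s_\rho$ appears $c_{\rho a}$ times. Its length is a multiple of $p$ and is at most $R$. Extend it to length $R$ with copies of a single element of $P$, which does not change its sum. We obtain $s_{a,1},\dots,s_{a,R}\in P$ with
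\begin{equation}\label{degenerate}
\sum_{t=1}^Rs_{a,t}+\sum_{i\in J}c_{ia}y_i=0.
\end{equation}

\medskip
\noindent\emph{Perturbing around a cycle.} Let $Z$ be the span of the $y_i$, the $s_{a,t}$ and $s'$. The $2\ell$ vectors $d_i$ and $d'_k$ are independent modulo the span of the $y_i$, and this span has codimension at most $rR+1$ in $Z$. So after discarding at most $rR+1$ of them we are left with vectors that are independent modulo $Z$. At least $rR$ of each kind survive. Label $rR$ of each kind as $d_{a,t}$ and $d'_{a,t}$, where $a\leq r$ and $t$ is taken modulo $R$, and put
\[
u_{a,t}=s_{a,t}+d_{a,t}+d'_{a,t},\qquad u'_{a,t}=s'-d_{a,t+1}-d'_{a,t}.
\]
All these elements lie in $\Phi$. They satisfy \eqref{contracted}, because the perturbations cancel, $Rs'=0$, and \eqref{degenerate} holds.

It remains to check that this solution is generic. Suppose that
\[
\sum_{a,t}(\alpha_{a,t}u_{a,t}+\alpha'_{a,t}u'_{a,t})+\sum_{i\in J}\beta_iy_i=0.
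\]
Reduce modulo $Z$. The coefficient of $d'_{a,t}$ shows that $\alpha_{a,t}=\alpha'_{a,t}$, and the coefficient of $d_{a,t}$ shows that $\alpha_{a,t}=\alpha'_{a,t-1}$. So for each $a$ these $2R$ coefficients have a common value $\alpha_a$. If we subtract $\alpha_a$ times the $a$th equation of \eqref{contracted} for every $a$, we are left with a relation among the $y_i$ alone, and that must be trivial.
\end{proof}

We now show that the hypothesis on the coefficients is necessary. That some choices of coefficients allow unexpectedly large sets was already observed, for symmetric equations, in \cite{FY}.

\begin{proposition}\label{subfield}
Let $q=p^e$, and let $\cE$ be a system over $\F_q$ that is not equivalent to one with coefficients in $\F_p$. Then $\ex(n,\cE)\geq N^{1/e}$.
\end{proposition}

\begin{proof}
Put the system in reduced row echelon form. Raising every coefficient to the $p$th power gives a different matrix in reduced row echelon form, which therefore has a different row space of the same dimension. A solution that lies in $\F_p^n$ satisfies both systems, so it is not generic.
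\end{proof}

Corollary \ref{answer} follows: for its second part take the coefficients $1,\xi,-1-\xi$, where $\xi\notin\F_p$, together with $k-1$ pairs $1,-1$. One can also ask the weaker question in which a set must avoid generic solutions of \emph{all} invariant equations in $2k+1$ variables at once. For odd $q$ one of these equations has its coefficients in $\F_p$, so Theorem \ref{main} again gives the exponent $O_q(1/k)$. For even $q$ none of them is equivalent to an equation over $\F_2$, so $\F_2^n$ avoids them all.

We have made no attempt to optimize the constant $C$, but it does have to grow with $p$. The following construction, which uses sparse random vectors as in \cite{BGH}, shows that it is at least $p/(8\log p)$.

\begin{proposition}\label{pdependence}
Let $q=p\geq7$, let $m$ be a multiple of $p$, and let $\cE$ be the equation $x_1+\dots+x_m=0$. Then $\ex(n,\cE)\geq\exp(pn/8m)-2$.
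\end{proposition}

\begin{proof}
Choose $T=\lfloor\exp(pn/8m)\rfloor$ vectors in $\{0,1\}^n$, making each coordinate equal to $1$ independently with probability $\tau=p/6m$. A sum of $m$ such coordinates is divisible by $p$ with probability at most
\[
(1-\tau)^m+\binom mp\tau^p\leq\exp(-p/6)+2^{-p}\leq\exp(-p/7).
\]
Two of the vectors coincide with probability $(1-2\tau(1-\tau))^n\leq\exp(-pn/4m)$. So the expected number of coinciding pairs and the expected number of $m$-sets with sum zero are each at most $1/2$. For some choice, deleting one vector removes them all.
\end{proof}

\section{The integer case}\label{intsec}

Two new features appear in the integers. We can no longer divide, so the rare coefficients have to be built out of several popular ones, and the resulting cycles have to be tied to one another. Also, linear algebra must be done with some control over the \emph{height} of a relation, by which we mean the largest absolute value of its coefficients.

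\begin{proof}[Proof of Theorem \ref{integers}]
Call an integer \emph{popular} if it occurs at least $g/2L^2$ times among the $c_i$, and let $\Gamma$ be the set of popular integers. Fewer than $g$ of the $c_i$ are not popular, so the elements of $\Gamma$ have highest common factor $1$. Since $\sum_ic_i=0$, at least $m/(L+1)$ of the $c_i$ have each sign, and since $g\leq m$ it follows that $\Gamma$ contains integers of both signs. There are therefore positive integers $n_v$ with $\sum_{v\in\Gamma}n_vv=0$, and every integer $c\in[-L,L]$ can be written as $\sum_{v\in\Gamma}n_v(c)v$ with non-negative integers $n_v(c)$. There are only finitely many possible $\Gamma$, so all these numbers can be bounded in terms of $L$.

A minimal zero-sum sequence of non-zero integers in $[-L,L]$ has length at most $2L$. Indeed, it can be ordered so that its partial sums lie in $(-L,L]$, and they must be distinct. Let $S=S(L)$ be the total length of all such sequences, counted up to reordering. Let $R_v=Bn_v$, where $B=L^2+S\max_{v,c}n_v(c)$, and put
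\[
R=\sum_{v\in\Gamma}R_v,\qquad k=S+L^2+2,\qquad\ell=(k+1)R,\qquad j=\lfloor g/(4L^2R)\rfloor.
\]
Choose $C(L)$ to be at least $768L^2R\ell^2$ for every $\Gamma$. We may assume that $g>C$, in which case $j\geq2$ and $96\ell^2/j\leq C/g$. Assuming as we may that $H$ is a positive integer, let
\[
H_1=2RH,\qquad H_2=(k+1)!\,H_1^{k+1},\qquad\Lambda=[-H_2,H_2]\cap\Z,\qquad M=|\Lambda|^{2\ell+m+k},
\]
and apply Proposition \ref{tool}.

\medskip
\noindent\emph{Contracting the equation.} For each $v\in\Gamma$, set aside $2R_v$ groups of $j$ variables with coefficient $v$, and let $J$ index the other variables. Then $\sum_{i\in J}c_i=0$. By Lemma \ref{expand} with $\Lambda_0=[-H,H]\cap\Z$, it suffices to find a solution of
\begin{equation}\label{contractedZ}
\sum_{v\in\Gamma}v\sum_{t=1}^{R_v}(u_{v,t}+u'_{v,t})+\sum_{i\in J}c_iy_i=0
\end{equation}
with $u_{v,t},u'_{v,t}\in\Phi$ and $y_i\in A$, all of whose relations of height at most $H$ are multiples of \eqref{contractedZ}.

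\medskip
\noindent\emph{Absorbing the remaining variables.} Partition $(c_i)_{i\in J}$ into minimal zero-sum sequences. The copies of any one sequence form a batch, with one string for each position in that sequence. There are at most $S$ strings. As before, each string $\rho$ has a single coefficient $c_\rho$, and in each batch the strings have a common length and the $c_\rho$ add up to zero. Using one root for each batch, we obtain $y_i\in A$ and $s_\rho\in P$ such that the $d_i$, $d'_i$ and $y_i$ together are $\Lambda$-independent and
\[
\sum_\rho c_\rho s_\rho+\sum_{i\in J}c_iy_i=0.
\]

Fix $z_0\in P$. For each pair $v>0>v'$ in $\Gamma$, choose in turn a further element $z_{vv'}\in P$. Since $|P|>M$, we can do this so that every $z_{vv'}$ has coefficient zero in every relation of height at most $H_2$ among the $y_i$ and the elements $s_\rho$, $s'$, $z_0$ and $z_{vv'}$. Call these last elements the \emph{base points}. There are at most $k$ of them.

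We now make a list for each $v\in\Gamma$. Put $n_v(c_\rho)$ copies of each $s_\rho$ into the list for $v$. For each pair $v>0>v'$, put $|v'|$ copies of $z_{vv'}$ into the list for $v$, and $v$ copies into the list for $v'$. The list for $v$ now has some length $R_v'\leq R_v$, and $\sum_vR'_vv=0$. Extend it to length $R_v$ with copies of $z_0$, and call its entries $s_{v,t}$. In the sum $\sum_vv\sum_ts_{v,t}$ the contributions of $z_0$ and of each $z_{vv'}$ cancel, so
\begin{equation}\label{degenerateZ}
\sum_{v\in\Gamma}v\sum_{t=1}^{R_v}s_{v,t}+\sum_{i\in J}c_iy_i=0.
\end{equation}

\medskip
\noindent\emph{Perturbing around cycles.} Divide the $d_i$ and $d'_i$ into $k+1$ families, each containing $R$ of each kind. We claim that for some family, every relation of height at most $H_1$ among that family, the $y_i$ and the base points has zero coefficients on the family. If not, choose an offending relation for each family. The coefficients of the base points give $k+1$ vectors in $\Z^k$ with entries bounded by $H_1$. By Cramer's rule some non-trivial integer combination of them, with coefficients bounded by $k!\,H_1^k$, is zero. The same combination of the relations is a non-trivial relation of height at most $H_2$ among the $d_i$, $d'_i$ and $y_i$, which is a contradiction.

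Label the members of such a family as $d_{v,t}$ and $d'_{v,t}$, with $t$ taken modulo $R_v$, and put
\[
u_{v,t}=s_{v,t}+d_{v,t}+d'_{v,t},\qquad u'_{v,t}=s'-d_{v,t+1}-d'_{v,t}.
\]
These lie in $\Phi$, and they satisfy \eqref{contractedZ} because of \eqref{degenerateZ} and the fact that $\sum_vR_vv=0$.

Now take any relation of height at most $H$ among the $u_{v,t}$, $u'_{v,t}$ and $y_i$. Written out in terms of the family, the base points and the $y_i$, it has height at most $H_1$. The coefficients of the $d_{v,t}$ and $d'_{v,t}$ must vanish, so for each $v$ all the $u_{v,t}$ and $u'_{v,t}$ have the same coefficient $\alpha_v$. The coefficient of $z_{vv'}$ must then vanish as well, which says that $|v'|\alpha_v+v\alpha_{v'}=0$. Hence $\alpha_v=\alpha v$ for some $\alpha$ independent of $v$. Since $\Gamma$ has highest common factor $1$, this $\alpha$ is an integer, and $|\alpha|\leq H$. Subtracting $\alpha$ times \eqref{contractedZ} leaves a relation among the $y_i$ of height at most $(L+1)H\leq H_2$, which must be trivial.
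\end{proof}

A maximal subset $A$ of $[N]$ with no solution in distinct integers satisfies $N\leq|A|+m|A|^{m-1}$. So the exponent in Theorem \ref{integers} has the right order whenever $g$ is proportional to $m$. When $g$ is small the behaviour is different, as one sees from a digit construction of the kind used by Ruzsa \cite{Ruz}.

\begin{example}\label{digits}
There are subsets of $[N]$ of size $\Omega_k(N^{1/\log_2(2k+2)})$ that contain no solution in distinct integers of the equation
\[
y+2(a_1+\dots+a_k)=y'+2(b_1+\dots+b_k).
\]
\end{example}

\begin{proof}
Take the integers whose digits in base $2k+2$ are all $0$ or $1$. No carries occur on either side, so the equation holds digit by digit. Reducing each digit modulo $2$ shows that $y=y'$.
\end{proof}

We do not know whether this is essentially the worst that can happen.

\begin{problem}
Fix $L$. Is there a constant $C$ such that, for every invariant equation with $m\geq3$ non-zero coefficients in $[-L,L]$, a subset of $[N]$ with no solution in distinct integers has size $O(N^{C/\log m})$?
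\end{problem}

Finally, Theorem \ref{main} determines the exponent only up to a factor that depends on $p$ and $r$. For a single equation, the best constant lies between multiples of $p/\log p$ and $p^{10}$.

\begin{problem}
What is the order of magnitude, as a function of $p$, of the least $C$ for which every invariant equation $\cE$ over $\F_p$ with $m\geq3$ non-zero coefficients satisfies $\ex(n,\cE)\leq N^{C/m+o(1)}$?
\end{problem}

\end{document}
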